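\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\p}{\partial}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mH}{\mathcal{H}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}

\title[The area of minimal doublings]{The area of minimal surfaces near a surface of multiplicity two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Sigma$ be a closed two-sided minimal surface in a three-manifold, with no two-valued Jacobi fields. We prove that every stationary integral varifold close to $2\Sigma$, other than $2\Sigma$ itself, has area strictly less than $2|\Sigma|$, and we bound the deficit from below. Nothing is assumed about genus, symmetry or the shape of the necks. The hypothesis on $\Sigma$ holds for nondegenerate spheres of index one, and it can always be achieved by a small conformal change of the metric. For the equator and the Clifford torus in $S^3$ we obtain the same inequality for embedded surfaces whose distance to $\Sigma$ is polynomially small in their genus.
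\end{abstract}

\maketitle

\section{Introduction}

A doubling of a minimal surface $\Sigma$ is a minimal surface that resembles two copies of $\Sigma$ joined by small necks. Doublings have been constructed by gluing \cite{KY,Kap,KM}, by min-max \cite{KMN} and by eigenvalue optimization \cite{KKMS}. For generic metrics, every two-sided embedded minimal surface of index one admits them \cite{CS}. The area is always found to be below $2|\Sigma|$, for a reason particular to each construction. For instance, Kapouleas and McGrath compute that their surfaces have area $2|\Sigma|-(1+o(1))\pi\sum\tau_i^2$, where the $\tau_i$ are the radii of the necks. We address the question of whether the inequality holds for \emph{every} minimal surface near $2\Sigma$. The difficulty is that such a surface may have arbitrarily complicated topology, and that the deficit is of lower order than the terms in the second variation of area.

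Let $N$ be a closed oriented Riemannian three-manifold and let $\Sigma\subset N$ be a closed, connected, two-sided, embedded minimal surface. Write $z$ for the signed distance to $\Sigma$ and
\[
L=\Delta+q,\qquad q=|A_\Sigma|^2+\mathrm{Ric}(\p_z,\p_z),
\]
for the Jacobi operator. A \emph{two-valued Jacobi field} is a pair $\pm f$, where $f\geq0$ is a continuous function in $W^{1,2}(\Sigma)$, not identically zero, such that $Lf=0$ on $\{f>0\}$ and
\begin{equation}\label{eq:inner}
\int_\Sigma 2\langle\nabla_{\nabla f}X,\nabla f\rangle-|\nabla f|^2\dv X+f^2\dv(qX)=0
\end{equation}
for all vector fields $X$ on $\Sigma$. For a varifold $V$ we denote by $|V|$ its mass and by $\theta=\max_{\spt V}\dist(\cdot,\Sigma)$ its height. The main theorem is the following.

\begin{theorem}\label{thm:main}
Suppose that $\Sigma$ has no two-valued Jacobi fields. Then there are $\epsilon,c>0$ such that every stationary integral $2$-varifold $V$ with $|V|\leq\frac52|\Sigma|$ and $0<\theta\leq\epsilon$ satisfies
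\[
|V|\leq2|\Sigma|-c\,\frac{\theta^2}{(\log\theta)^2}.
\]
\end{theorem}

By the monotonicity formula, the theorem applies to all stationary integral varifolds $V\neq2\Sigma$ in a weak neighbourhood of $2\Sigma$. Thus $2\Sigma$ is a strict local maximum of area among them.

The hypothesis expresses the nondegeneracy of $2\Sigma$. The absolute value of an ordinary Jacobi field satisfies \eqref{eq:inner}, so the hypothesis forces $L$ to be invertible. It also rules out infinitesimal deformations into two sheets that cross or branch. It can be verified in the following cases.

\begin{corollary}\label{cor:cases}
The conclusion of Theorem \ref{thm:main} holds
\begin{enumerate}
\item[(a)] if $\Sigma$ is a sphere of index one and nullity zero;
\item[(b)] for any $\Sigma$ and almost every $\kappa\in\R$, once the metric of $N$ is multiplied near $\Sigma$ by $e^{-\kappa z^2/2}$.
\end{enumerate}
\end{corollary}

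When two-valued Jacobi fields are present, our argument gives a weaker statement.

\begin{theorem}\label{thm:genus}
Suppose that $\Sigma$ is unstable and that each of its Jacobi fields is the normal part of a Killing field of $N$. There are $\epsilon,C>0$ with the following properties.
\begin{enumerate}
\item[(a)] A stationary integral $2$-varifold with $|V|\leq\frac52|\Sigma|$ and $\theta\leq\epsilon$ has $|V|\leq2|\Sigma|+C\theta^{2+1/200}$.
\item[(b)] A closed connected embedded minimal surface $M$ of genus $\gamma$, with $|M|\leq\frac52|\Sigma|$ and $\theta\leq\epsilon(1+\gamma)^{-400}$, has $|M|<2|\Sigma|$.
\end{enumerate}
\end{theorem}

This covers every nondegenerate unstable surface. It also covers the equator and the Clifford torus of the round sphere, with bounds $8\pi$ and $4\pi^2$. We have not optimized the exponents, and we have not been able to remove the genus from (b).

\subsection*{Outline}
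In Section \ref{sect:flux} we attach to $V$ a positive measure $\mu$ on $\Sigma$, the flux of $V$ through $\{z=0\}$. We show that half the gap between the sheets is approximately a potential of $\mu$. In Section \ref{sect:sheets} we prove that, wherever the flux is small, $V$ either consists of two smooth graphs or is too thin to matter. This leaves a controlled number of small balls, in which the structure of $V$ is unknown. In Section \ref{sect:area} we compute the area over these balls by the first variation along a vector field that dilates each of them. The field can be chosen monotone, and together with the positivity of $\mu$ this determines the sign. The theorems are proved in Section \ref{sect:proofs} and the corollary in Section \ref{sect:fields}.

\section{The flux measure}\label{sect:flux}

In Sections \ref{sect:flux}--\ref{sect:area} we assume only that the Jacobi fields of $\Sigma$, if there are any, come from Killing fields. The varifold $V$ is stationary and integral, $|V|\leq\frac52|\Sigma|$, and $\theta>0$ is small. Constants depend only on $N$ and $\Sigma$.

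As $\theta\to0$, the compactness and constancy theorems \cite{Allard,Simon} show that $V$ approaches $\Sigma$ or $2\Sigma$. All our inequalities are obvious in the first case, so we assume the second.

\subsection{First variation}
In Fermi coordinates the metric is $g_z+dz^2$, and the area element of $g_z$ is $(1-qz^2/2+O(z^3))\,dA$. Let $\pi$ be the projection to $\Sigma$. We write $B_r(x)$ for balls in $\Sigma$ and $\mathbf B_r(p)$ for balls in $N$. By monotonicity, $\|V\|(\mathbf B_r(p))\leq Cr^2$. Let $\nu'$ be the horizontal part of a unit normal to a tangent plane of $V$, and set
\[
e=|\nu'|^2=|\nabla^Vz|^2 .
\]
The tangential divergence of $\p_z$ is $-qz+O(z^2+e)$. Hence, for any test function $\psi$,
\begin{equation}\label{eq:vert}
\int\nabla^V\psi\cdot\nabla^Vz\,dV=\int\psi\,\big(qz+O(z^2+e)\big)\,dV .
\end{equation}
Taking $\psi=z$, and then a truncation of $z$ at height $\eta$, we obtain
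\begin{equation}\label{eq:energy}
\int e\,dV=\int qz^2\,dV+O(\theta^3)\leq C\theta^2,\qquad \int_{\{|z|\leq\eta\}}e\,dV\leq C\eta\theta .
\end{equation}
For a large constant $C_0$, equation \eqref{eq:vert} also shows that $y=|z|+C_0z^2$ satisfies $\Delta_Vy\geq-Cy$ weakly. The mean value inequality \cite{MS}, \cite[\S\S17--18]{Simon} then gives
\begin{equation}\label{eq:mean}
|z(p)|\leq Cr^{-2}\int_{\mathbf B_r(p)}|z|\,dV
\end{equation}
for $p\in\spt V$ and all $r$ below a fixed radius.

Next let $\phi\in C^2(\Sigma)$, and let $H$ be smooth with $|H|\leq2\theta$ and $|H'|\leq1$ on $[-\theta,\theta]$. The tangential divergence of $\nabla(\phi\circ\pi)$ is $\Delta\phi+O((|z|+|\nu'|)\|\phi\|_{C^2})$. Combine the first variation along $H(z)\nabla(\phi\circ\pi)$ with \eqref{eq:vert} for $\psi=\phi H'(z)$. The result is
\begin{equation}\label{eq:H}
\int\big(H(z)\Delta\phi+zH'(z)\,q\phi\big)\,dV=\int\phi\,H''(z)\,e\,dV+O(\theta^2\|\phi\|_{C^2}).
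\end{equation}

If $L$ has a kernel, we normalize the position of $V$. The isometric images of $\Sigma$ near $\Sigma$ form a manifold with tangent space $\ker L$. Choose one that minimizes $\int\dist^2dV$, and move it back to $\Sigma$ together with $V$. By \eqref{eq:mean}, the new height is at most a constant times the old one. If it is zero, then $V=2\Sigma$ and there is nothing to prove. Otherwise we call the new height $\theta$, and the first order condition at the minimum gives
\begin{equation}\label{eq:normal}
\Big|\int z\phi\,dV\Big|\leq C\theta^2\|\phi\|_{C^0}\qquad\text{for }\phi\in\ker L .
\end{equation}

\subsection{Approximation by two graphs}
We use the Lipschitz approximation theorem for integral varifolds of Almgren \cite[Chapter 3]{Almgren} and Menne \cite[\S3]{Menne}, in the following form.

\begin{theorem}[Almgren, Menne]\label{thm:lip}
Suppose that $r$, $\theta/r$ and $r^{-2}\int_{\pi^{-1}B_{8r}}e\,dV$ are small. Suppose also that $\|V\|(\pi^{-1}B_{r'})/|B_{r'}|$ is close to $2$ for $r\leq r'\leq8r$. Then there are functions $-\theta\leq u_-\leq u_+\leq\theta$ on $B_r$, with Lipschitz constant at most $C$, such that the difference between $V$ and the sum of their graphs has total variation over $B_r$ at most $C\int_{\pi^{-1}B_{8r}}e\,dV$.
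\end{theorem}

The references treat Euclidean varifolds with controlled first variation. They bound the error by the mass of the set where the tilt, or the scaled first variation, exceeds a fixed threshold in some ball. After embedding $N$ isometrically, $V$ has bounded mean curvature, so for small $r$ only the tilt can do so. The stated bound is then the weak estimate for the maximal function of $e$.

We apply Theorem \ref{thm:lip} on balls of a fixed radius. On overlaps the functions agree outside a set of measure $C\theta^2$, so a partition of unity produces uniformly Lipschitz functions $u_-\leq u_+$ on all of $\Sigma$. Their graphs differ from $V$ by mass at most $C\theta^2$. By \eqref{eq:energy},
\begin{equation}\label{eq:lip}
\|\nabla u_\pm\|_{L^2}\leq C\theta,\qquad \big|\pi_*\|V\|-2\,dA\big|(\Sigma)\leq C\theta^2 .
\end{equation}
It follows that Theorem \ref{thm:lip} applies on every small ball of radius at least $\theta^{1/2}$.

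\begin{lemma}\label{lem:mean}
We have $\|u_++u_-\|_{L^2}\leq C\theta^{5/4}$.
\end{lemma}

\begin{proof}
Put $u=u_++u_-$. Any $\psi\in C^1(\Sigma)$ can be written as $L\phi+\phi_0$, with $\phi_0\in\ker L$ and $\|\phi\|_{C^2}+\|\phi_0\|_{C^0}\leq C\|\psi\|_{C^1}$. Equations \eqref{eq:H}, with $H(z)=z$, and \eqref{eq:normal} yield $|\int u\psi|\leq C\theta^2\|\psi\|_{C^1}$. Let $\psi$ be a mollification of $u$ at scale $\theta^{1/2}$. Then $\|\psi\|_{C^1}\leq C\theta^{1/2}$ and $\|u-\psi\|_{L^2}\leq C\theta^{3/2}$. Therefore $\int u^2\leq C\theta^{5/2}$.
\end{proof}

\subsection{The smoothed gap}
We fix the parameters
\begin{equation}\label{eq:param}
\begin{gathered}
\delta=\tfrac1{200},\qquad \ell=|\log\theta|,\qquad h_0=\theta^{1+2\delta},\\
\rho=\theta^{4\delta},\qquad s=\theta^{6\delta},\qquad t=s^4 .
\end{gathered}
\end{equation}
Note that $\theta^{1/8}\leq t\ll s\ll\rho$, $s\theta/\rho=h_0$ and $t\theta\leq sh_0$.

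Choose a smooth, even, convex function $Z$ with $Z(z)=|z|$ for $|z|\geq\theta^2$. Define two positive measures on $\Sigma$ by
\[
\omega=\tfrac12\pi_*\big(Z(z)\|V\|\big),\qquad \mu=\tfrac12\pi_*\big(Z''(z)\,e\,\|V\|\big).
\]
Since $|zZ'-Z|\leq\theta^2$, equation \eqref{eq:H} becomes
\begin{equation}\label{eq:omega}
\int L\phi\,d\omega=\int\phi\,d\mu+O(\theta^2\|\phi\|_{C^2}).
\end{equation}
In particular $\mu(\Sigma)\leq C\theta$. Let $P=\exp(t^2\Delta)$ be the heat operator of $\Sigma$ and set
\[
F=P\omega .
\]
At distances larger than $s$, the kernel of $P$ and its derivatives are smaller than any power of $\theta$. We absorb these tails into the error terms.

\begin{proposition}\label{prop:F}
The function $F$ satisfies $0\leq F\leq2\theta$ and
\begin{gather}
LF=P\mu+O(t\theta),\label{eq:LF}\\
\int_\Sigma(u_\pm\mp F)^2+\int(|z|-F\circ\pi)^2\,dV\leq Ct^2\theta^2,\label{eq:close}\\
\int_\Sigma F\geq c\theta,\qquad \int_{\{F\leq\eta\}}|\nabla F|^2\leq C\eta\theta\quad\text{for all }\eta>0.\label{eq:Fenergy}
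\end{gather}
\end{proposition}

\begin{proof}
The upper bound for $F$ follows from \eqref{eq:lip}, and so does $P(q\omega)=qF+O(t\theta)$. Insert the heat kernel, whose $C^2$ norm is $O(t^{-4})$, in \eqref{eq:omega}. Since $\theta^2t^{-4}\leq t\theta$, we get \eqref{eq:LF}.

Let $w=(u_+-u_-)/2$. Up to a measure of mass $C\theta^3$, the density of $\omega$ is $(Z(u_+)+Z(u_-))/2$. This differs from $w$ by at most $|u_++u_-|+\theta^2$. Lemma \ref{lem:mean} gives $\|F-Pw\|_{L^2}\leq C\theta^{5/4}$, and \eqref{eq:lip} gives $\|Pw-w\|_{L^2}\leq Ct\theta$. Using Lemma \ref{lem:mean} once more, we obtain the bound for the first term in \eqref{eq:close}. The bound for the second follows, because $V$ differs from the two graphs by mass $C\theta^2$.

By \eqref{eq:mean} at a fixed radius, $\int|z|\,dV\geq c\theta$. With \eqref{eq:close}, this bounds $\int F$ from below. Finally, $-\Delta F\leq C\theta$ because $P\mu\geq0$. Multiplying by $\min(F,\eta)$ and integrating gives the last inequality.
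\end{proof}

Let $G$ be the Green's function of $\Sigma$, with $\Delta_xG=\delta_y-|\Sigma|^{-1}$, and let $G_t=PG$. Equation \eqref{eq:LF} gives
\begin{equation}\label{eq:green}
\Delta F=P\mu+b,\qquad F=\mathrm{const}+G_t*\mu+G*b,\qquad |b|\leq C\theta .
\end{equation}
At distance $d$ from the pole we have the standard bounds $|G_t|\leq C(1+|\log(d+t)|)$ and $|\nabla G_t|\leq C/d$.

\section{Comparison with two smooth sheets}\label{sect:sheets}

\subsection{Balls of small flux}
A catenoidal neck that joins two sheets at distance $a$ has flux comparable to $a/|\log a|$. The next lemma shows that, at our resolution, no connection between the sheets carries less.

\begin{lemma}\label{lem:split}
Let $h\geq h_0$ and suppose that $\mu(B_\rho(x))\leq h$. Then one of the following holds.
\begin{enumerate}
\item[(i)] $F\leq Ch\ell$ on $B_{8s}(x)$, and $|z|\leq Ch\ell$ on the part of $\spt V$ over this ball.
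\item[(ii)] $\mu(B_{8s}(x))=0$, and over this ball $V$ is the sum of the graphs of two smooth functions $v_-<-\theta^2<\theta^2<v_+$, with $|\nabla^kv_\pm|\leq C\theta s^{-k}$ for $k\leq2$.
\end{enumerate}
\end{lemma}

\begin{proof}
All balls in $\Sigma$ are centred at $x$. In \eqref{eq:green}, the part of $\mu$ in $B_\rho$ contributes at most $Ch\ell$. The remaining terms have gradient at most $C\theta/\rho$ on $B_{100s}$. Hence
\[
\operatorname{osc}_{B_{100s}}F\leq Ch\ell .
\]
Put $a=F(x)$ and let $K$ be a large constant. If $a\leq Kh\ell$, then (i) follows from \eqref{eq:mean} with $r=s$ and from \eqref{eq:close}, since $t\theta/s\leq h$.

Assume that $a>Kh\ell$. Then $F\geq0.9\,a$ on $B_{100s}$, and \eqref{eq:close} implies
\begin{equation}\label{eq:band}
\|V\|\big(\pi^{-1}B_{100s}\cap\{|z|\leq3a/4\}\big)\leq Cs^2h^2/a^2 .
\end{equation}
Take a smooth convex function $Z_*$, equal to $|z|$ for $|z|\geq3a/4$, with $Z_*''\geq c/a$ on $[-a/2,a/2]$. Let $\phi$ be a cut-off function equal to $1$ on $B_{40s}$ and supported in $B_{50s}$. Subtract the identities \eqref{eq:H} for $Z_*$ and $Z$, and use \eqref{eq:band}. This gives
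\[
\int\phi\,Z_*''\,e\,dV\leq2\mu(B_\rho)+C\Big(\frac{h^2}{a}+\theta s^2+\frac{\theta^2}{s^2}\Big)\leq Ch .
\]
Therefore
\begin{equation}\label{eq:bandenergy}
\int_{\pi^{-1}B_{40s}\cap\{|z|\leq a/2\}}e\,dV\leq Cah .
\end{equation}

Suppose that some $p\in\spt V$ over $B_{20s}$ has $|z(p)|\leq a/8$. Let $\zeta=\zeta(z)$ be a cut-off function with $|\zeta'|\leq C/a$, equal to $1$ for $|z|\leq a/4$ and to $0$ for $|z|\geq a/2$. The density of $V$ at $p$ is at least one. The monotonicity formula with weight $\zeta$ \cite[\S18]{Simon} thus gives
\[
1\leq Cs^{-2}\int_{\mathbf B_s(p)}\zeta\,dV+C\int_{\mathbf B_s(p)}\frac{|\nabla^V\zeta|}{\dist(p,\cdot)}\,dV .
\]
The second integrand vanishes on $\mathbf B_{a/8}(p)$, and the integral of $\dist(p,\cdot)^{-2}$ outside that ball is at most $C\ell$. By Cauchy--Schwarz, \eqref{eq:band} and \eqref{eq:bandenergy},
\[
1\leq Ch^2/a^2+C(h\ell/a)^{1/2}\leq CK^{-1/2}.
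\]
We fix $K$ so large that this is impossible.

Consequently, over $B_{20s}$ the varifold is the sum of two stationary pieces, one in $\{z>a/8\}$ and one in $\{z<-a/8\}$. Since $a/8>\theta^2$, the measure $\mu$ vanishes there. By \eqref{eq:close}, we have $u_-<0<u_+$ on $B_{20s}$ outside a set of measure $o(s^2)$. So each piece has area ratio $1+o(1)$ at scale $s$. By Allard's theorem \cite{Allard}, each is a single graph of small slope over $B_{9s}$. The zero function also solves the minimal surface equation, so the derivative bounds follow from linear interior estimates.
\end{proof}

\subsection{The area defect and the stress}
Consider the signed measure
\[
\mD=\pi_*\Big(\big(1-\tfrac12e+\tfrac12qz^2\big)\|V\|\Big)-2\,dA .
\]
It measures the failure of the second order expansion of area for two graphs. By \eqref{eq:energy},
\begin{equation}\label{eq:total}
\mD(\Sigma)=|V|-2|\Sigma|+O(\theta^3).
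\end{equation}
Write $(\cdot)^\circ$ for the trace-free part with respect to $g_0$, and introduce the tensor-valued measures
\[
T=\pi_*\big((\nu'\otimes\nu')^\circ\,\|V\|\big),\qquad T_F=2(\nabla F\otimes\nabla F)^\circ\,dA .
\]
Each of $\mD$, $T$ and $T_F$ has total variation at most $C\theta^2$.

Extend a vector field $X$ on $\Sigma$ so that it does not depend on $z$. Its tangential divergence is $\dv_{g_z}X-\frac12(\mathcal L_Xg_z)(\nu',\nu')$, which equals
\[
\dv X-\tfrac12z^2X(q)-\langle\nabla_{\nu'}X,\nu'\rangle+O\big((\theta^3+\theta e)\|X\|_{C^1}\big).
\]
Stationarity therefore takes the form
\begin{equation}\label{eq:horiz}
\int\dv X\,d\mD=\int\langle\nabla X,dT\rangle+\frac12\int z^2\dv(qX)\,dV+O(\theta^3\|X\|_{C^1}).
\end{equation}

\begin{proposition}\label{prop:light}
Let $h\geq h_0$, and let $W\subset\Sigma$ be a Borel set such that $\mu(B_\rho(x))\leq h$ for all $x\in W$. Then
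\[
|\mD|(W)+|T-T_F|(W)\leq C\theta h\ell .
\]
If $W=\Sigma$, then also $\int F\,P\mu\leq C\theta h\ell$.
\end{proposition}

\begin{proof}
Cover $W$ by balls $B_s(x_i)$, with $x_i\in W$, so that the balls $B_{8s}(x_i)$ have bounded overlap. Let $n(x)$ be the number of points of $V$ over $x$, counted with multiplicity. The Jacobian of $\pi$ along $V$ is $(1-e)^{1/2}(1+qz^2/2+O(\theta^3))$. By the area formula,
\begin{equation}\label{eq:D}
\mD=(n-2)\,dA+\pi_*\big(O(e^2+\theta^2e+\theta^3)\|V\|\big).
\end{equation}

On a ball of type (i), Theorem \ref{thm:lip} bounds $\int_{B_s}|n-2|$ by $C\int_{\pi^{-1}B_{8s}}e\,dV$. Apply \eqref{eq:energy} and \eqref{eq:Fenergy} with $\eta=Ch\ell$. It follows that the union of these balls has measure at most $C\theta h\ell$ for each of $|\mD|$, $|T|$ and $|T_F|$.

On a ball of type (ii) we have $n=2$ and $e\leq C\theta^2/s^2$. The density of $\omega$ on $B_{8s}$ is $(v_+-v_-)/2+O(\theta^3/s^2)$. Hence
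\[
\nabla F=\tfrac12\nabla(v_+-v_-)+O(t\theta/s^2)\qquad\text{on }B_s .
\]
The function $v=v_++v_-$ has $L^2$ norm at most $C\theta^{5/4}$ by Lemma \ref{lem:mean}. By interpolation,
\[
\|\nabla v\|_{L^2(B_s)}\leq Ct^{-1}\|v\|_{L^2(B_{2s})}+Ct\|\nabla^2v\|_{L^2(B_{2s})}\leq Ct\theta/s .
\]
Thus $\|\nabla v_\pm\mp\nabla F\|_{L^2(B_s)}\leq Ct\theta/s=C\theta s^3$, while $\|\nabla v_\pm\|_{L^2(B_s)}\leq C\theta$. Together with \eqref{eq:D}, this gives
\[
|\mD|(B_s)+|T-T_F|(B_s)\leq C\theta^2s^3 .
\]
There are at most $Cs^{-2}$ balls and $\theta^2s\leq\theta h$, so the first assertion follows.

If $W=\Sigma$, alternative (i) holds at every point of $\spt\mu$. So $PF\leq Ch\ell$ on $\spt\mu$, and $\int F\,P\mu=\int PF\,d\mu\leq C\theta h\ell$.
\end{proof}

\section{The area estimate}\label{sect:area}

Both theorems rest on the following inequality.

\begin{proposition}\label{prop:area}
There are $r_0,c,C>0$ such that, for every $x_0\in\Sigma$ and $\rho\leq r\leq r_0$,
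\[
|V|-2|\Sigma|\leq-c\,\mu(B_r(x_0))^2+C\theta^2(r+\theta^\delta).
\]
\end{proposition}

\subsection{A monotone vector field}
Take a maximal disjoint family of balls $B_\rho(x_i)$ with $\mu(B_\rho(x_i))>h_0$. It has at most $C\theta^{-2\delta}$ members. Set
\[
\mH=B_{2r}(x_0)\cup\bigcup_iB_{3\rho}(x_i),\qquad \sigma=r+\theta^{\delta}.
\]
The radii of the balls in $\mH$ add up to at most $C\sigma$. Proposition \ref{prop:light} applies to $\Sigma\setminus\mH$ with $h=h_0$, and gives
\begin{equation}\label{eq:outside}
|\mD|(\Sigma\setminus\mH)+|T-T_F|(\Sigma\setminus\mH)\leq C\theta^2\sigma .
\end{equation}

Fix a finite cover of $\Sigma$ by relatively compact isothermal coordinate discs, and a subordinate partition of unity. Let $\chi$ be one of its functions, supported in a disc $U$ with coordinates $(x^1,x^2)$. For $k=1,2$, the projection of $\mH\cap U$ to the $k$-th axis is covered by finitely many intervals of total length $C\sigma$. Choose a smooth function $\xi_k$ on $\R$ with
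\[
0\leq\xi_k\leq C\sigma,\qquad0\leq\xi_k'\leq1,\qquad\xi_k'=1\text{ on these intervals}.
\]
We define
\[
Y=\xi_1(x^1)\p_1+\xi_2(x^2)\p_2,\qquad X=\chi Y .
\]
Then
\begin{equation}\label{eq:X}
\begin{gathered}
\|X\|_{C^0}+\|\nabla X\|_{L^1}\leq C\sigma,\qquad\|X\|_{C^1}\leq C,\\
\nabla X=\chi\,\mathrm{Id}+O(\sigma)\quad\text{on }\mH .
\end{gathered}
\end{equation}
Moreover $Y$ is monotone in the coordinates, in the sense that
\[
[Y](x,y):=\frac{(Y(x)-Y(y))\cdot(x-y)}{|x-y|^2}\geq0 .
\]
If $B_{2r}(x_0)\subset U$, then $[Y]=1$ on $B_{2r}(x_0)\times B_{2r}(x_0)$.

\subsection{Proof of Proposition \ref{prop:area}}
By \eqref{eq:outside} and \eqref{eq:X},
\[
\int\chi\,d\mD=\frac12\int\dv X\,d\mD+O(\theta^2\sigma).
\]
We evaluate the right side using \eqref{eq:horiz}. The last two terms there are $O(\theta^2\sigma)$, by \eqref{eq:lip} and \eqref{eq:X}. In the remaining term we may replace $T$ by $T_F$, at the cost of an error of the same size. Outside $\mH$ this is \eqref{eq:outside}. On $\mH$ it holds because both tensors are trace-free and the trace-free part of $\nabla X$ is $O(\sigma)$. An integration by parts now gives
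\begin{equation}\label{eq:poho}
\int\chi\,d\mD=-\int_\Sigma X(F)\,\Delta F+O(\theta^2\sigma).
\end{equation}

Write $dm=P\mu\,dA$ and substitute \eqref{eq:green} in \eqref{eq:poho}. We have $|\nabla G*b|\leq C\theta$ and $\|\nabla G*m\|_{L^1}\leq C\theta$, so all the terms that involve $b$ are $O(\theta^2\sigma)$. In isothermal coordinates, $G(x,y)-\frac1{2\pi}\log|x-y|$ is smooth. Also, $\nabla_xG$ is bounded for $x\in\spt\chi$ and $y\notin U$. We symmetrize in $x$ and $y$, as in the weak vorticity formulation of the Euler equations \cite{Delort,Schochet}, and find
\[
\int_\Sigma X(F)\,\Delta F=\frac1{4\pi}\iint_{U\times U}[X](x,y)\,dm(x)\,dm(y)+O(\theta^2\sigma).
\]
Here $[X](x,y)=\chi(x)[Y](x,y)+O(\sigma)$.

Choose $r_0$ so that $B_{2r}(x_0)\subset U$ whenever this ball meets $\spt\chi$. Since $m$ and $[Y]$ are nonnegative, we may discard all pairs except those in $B_{2r}(x_0)\times B_{2r}(x_0)$. Hence
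\[
\int\chi\,d\mD\leq-\frac1{4\pi}\,m(B_{2r}(x_0))\int_{B_{2r}(x_0)}\chi\,dm+C\theta^2\sigma .
\]
Sum over the partition of unity. As $t\ll r$, we have $m(B_{2r}(x_0))\geq\frac12\mu(B_r(x_0))$. The proposition then follows from \eqref{eq:total}. \qed

\section{Concentration of the flux}\label{sect:proofs}

It remains to find a small ball that carries enough flux. For Theorem \ref{thm:main} we obtain it by a blow-up argument, and for Theorem \ref{thm:genus} from the Gauss--Bonnet formula.

\subsection{Proof of Theorem \ref{thm:main}}
Since $L$ is invertible, no normalization of $V$ is needed. If the theorem fails, there is a sequence $V_j$ with $\theta_j\to0$ and
\[
|V_j|\geq2|\Sigma|-o(\theta_j^2/\ell_j^2).
\]
Apply Proposition \ref{prop:area} with radius $\max(r,\rho_j)$. It gives
\begin{equation}\label{eq:decay}
\mu_j(B_r(x))\leq C\theta_j\sqrt r+o(\theta_j/\ell_j),
\end{equation}
uniformly in $x\in\Sigma$ and $0<r\leq r_0$.

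Set $f_j=F_j/\theta_j$. Integrate \eqref{eq:decay} against $dr/r$ on $[t_j,r_1]$, for a fixed small $r_1$. This shows that
\[
\theta_j^{-1}\int_{B_{r_1}(x)}|G_{t_j}(x,y)|\,d\mu_j(y)\leq C\sqrt{r_1}\,|\log r_1|+o(1).
\]
Away from the pole the kernels $G_{t_j}$ are uniformly Lipschitz. By \eqref{eq:green}, the $f_j$ are therefore equicontinuous, and a subsequence converges uniformly to some $f\geq0$. By \eqref{eq:Fenergy}, $f\neq0$ and the $f_j$ are bounded in $W^{1,2}$. The convergence is strong in $W^{1,2}$, because $\Delta f_j$ is bounded in $L^1$ and
\[
\int\nabla f_j\cdot\nabla(f_j-f)=-\int(f_j-f)\,\Delta f_j\longrightarrow0 .
\]

By \eqref{eq:decay}, Proposition \ref{prop:light} applies with $W=\Sigma$ and $h=o(\theta_j/\ell_j)$. Its second assertion says that $\theta_j^{-1}\int f_j\,P\mu_j\to0$. With \eqref{eq:LF}, this gives $Lf=0$ on $\{f>0\}$. Its first assertion says that $\mD_j$ and $T_j-T_{F_j}$ have total variation $o(\theta_j^2)$.

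Now fix $X$, divide \eqref{eq:horiz} by $\theta_j^2$ and pass to the limit. By \eqref{eq:close} and \eqref{eq:lip}, the term containing $z^2$ tends to $\int f^2\dv(qX)$. The limiting identity is exactly \eqref{eq:inner}. So $\pm f$ is a two-valued Jacobi field, a contradiction. \qed

\subsection{Proof of Theorem \ref{thm:genus}}
Part (a) is Proposition \ref{prop:area} with $r=\rho$.

For part (b), the normalized height satisfies $\theta\leq C\epsilon(1+\gamma)^{-400}$. As $\Sigma$ is unstable, there is $\phi_1>0$ with $L\phi_1\geq c\phi_1$. Testing \eqref{eq:LF} against $\phi_1$ and using \eqref{eq:Fenergy}, we obtain $\mu(\Sigma)\geq c\theta$.

The Gauss equation and the Gauss--Bonnet formula give $\int_M|A|^2\leq C(1+\gamma)$. By the estimate of Choi and Schoen \cite{ChoiSchoen}, $|A|(p)\leq C/\rho$ whenever $\int_{M\cap\mathbf B_{\rho/4}(p)}|A|^2$ is below a fixed threshold. Hence there are at most $C(1+\gamma)$ points $x_i\in\Sigma$, at mutual distance at least $\rho$, such that $|A|\leq C/\rho$ over the complement of the balls $B_\rho(x_i)$. Recall that $\theta\ll\rho$ and that $M$ is embedded. By \eqref{eq:lip}, over the complement of the balls $B_{2\rho}(x_i)$ the surface consists of two graphs $v_-<v_+$. Their equation gives $|Lv_\pm|\leq C\theta^2/\rho^2$.

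Take a cut-off function $\phi$ with $\|\phi\|_{C^2}\leq C\rho^{-2}$, equal to $0$ on the balls $B_{3\rho}(x_i)$ and to $1$ outside the balls $B_{4\rho}(x_i)$. By \eqref{eq:omega} and Lemma \ref{lem:mean},
\[
\int\phi\,d\mu=\frac12\int(v_+-v_-)L\phi+O(\theta^{5/4}\rho^{-2})=O(\theta^{5/4}\rho^{-2})=o(\theta).
\]
So one of the balls $B_{4\rho}(x_i)$ has flux at least $c\theta/(1+\gamma)$. Proposition \ref{prop:area} gives
\[
|M|-2|\Sigma|\leq\theta^2\big(C\theta^{1/200}-c(1+\gamma)^{-2}\big),
\]
which is negative when $\epsilon$ is small. \qed

\section{Two-valued Jacobi fields}\label{sect:fields}

\subsection{The zero set}
We need a theorem of Tavares and Terracini \cite[Theorem 1.1]{TT}, in a special case. Let $f\geq0$ be a nonzero Lipschitz function on a planar domain, and let $q$ be smooth. Suppose that $\Delta f+qf$ is a positive measure supported on $\{f=0\}$, and that $f$ satisfies the Pohozaev identities which follow from \eqref{eq:inner}. Then $\{f=0\}$ consists of $C^{1}$ arcs and a locally finite set of singular points, at which finitely many arcs meet at equal angles. Along each arc, the limits of $|\nabla f|$ from the two sides are equal and nonzero.

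\begin{lemma}\label{lem:nodal}
The zero set of a two-valued Jacobi field is a finite graph, possibly empty, with no isolated vertices and no free ends. Changing the sign of $f$ across an edge gives a smooth local solution of $Lf=0$.
\end{lemma}

\begin{proof}
We work in isothermal coordinates, which only multiplies $q$ by a smooth factor. Equation \eqref{eq:inner} says that $\Phi=(\p f)^2$ satisfies $|\bar\p\Phi|\leq C|f||\nabla f|$ in the sense of distributions. So $\Phi\in W^{1,2}_{\mathrm{loc}}$, which gives $\nabla f\in L^p$ for all finite $p$, and then $\Phi$ is bounded. Thus $f$ is Lipschitz. Since $f\geq0$ and $Lf=0$ on $\{f>0\}$, the distribution $Lf$ is a positive measure on $\{f=0\}$. The theorem above applies, and the matching of the gradients gives the last assertion.

At an isolated vertex or a free end, $f$ would be a positive solution in a sector of angle greater than $\pi$. A barrier would then bound it from below, along the bisector, by a power of the distance smaller than one. This contradicts the Lipschitz bound.
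\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cases}]
(a) Let $\pm f$ be a two-valued Jacobi field. Its zero set is not empty, since $\ker L=0$. By Lemma \ref{lem:nodal} it contains a cycle, which separates the sphere. The restrictions of $f$ to the two sides span a two-dimensional space on which $\int(|\nabla\phi|^2-q\phi^2)$ vanishes. So the second eigenvalue of $-L$ is at most zero, contrary to the hypothesis.

(b) The conformal change leaves $\Sigma$ minimal, with the same induced metric, and replaces $q$ by $q+\kappa$. We must show that the numbers $\kappa$ for which $L+\kappa$ has a two-valued Jacobi field form a null set. Following the point of view of Taubes and Wu \cite{TW}, we regard them as critical values on a space of configurations of points.

Let $\pm f$ be such a field, and let $S$ be the set of vertices of its zero set. By Lemma \ref{lem:nodal}, $f=|\varphi|$ for a $W^{1,2}$ section $\varphi$ of a flat real line bundle $I$ over $\Sigma\setminus S$, and $(L+\kappa)\varphi=0$. Choose a smooth family of diffeomorphisms $\Psi_{S'}$ that take $S$ to the nearby configurations $S'$. On the product of this finite-dimensional family with the unit $L^2$ sphere in $W^{1,2}(I)$, consider
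\[
\mathcal R(S',\psi)=\frac{\int(|\nabla\psi|^2-q\psi^2)}{\int\psi^2},
\]
where the metric and $q$ are pulled back by $\Psi_{S'}$. Every two-valued Jacobi field whose vertices and bundle belong to this family gives a critical point of $\mathcal R$ with value $\kappa$. Indeed, the derivative in $\psi$ vanishes by the equation, and the derivative in $S'$ vanishes by \eqref{eq:inner}.

The function $\mathcal R$ is smooth and its Hessian is Fredholm. By Lyapunov--Schmidt reduction, its critical values near a given critical point are those of a smooth function of finitely many variables. They form a null set by Sard's theorem. The spaces involved are separable, and countably many families account for all pairs $(S,I)$. This proves (b).
\end{proof}

\subsection{The degenerate case}
Theorem \ref{thm:main} needs some hypothesis on $\Sigma$. For example, take a warped product $dz^2+a(z)^2g_0$, where $a$ is smooth and has critical points $z_j\to0$ with $a(z_j)>a(0)$. The slices $\{z=z_j\}$, taken twice, are stationary and have area larger than $2|\Sigma|$.

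When Jacobi fields are generated by isometries, Proposition \ref{prop:area} isolates what is left to understand. The strict inequality can fail only if the flux is spread over very many necks, so that no ball of radius $\theta^{1/50}$ carries more than $C\theta^{1+1/400}$ of it. A desingularization of two great spheres crossing at a small angle, with a very large number of handles, would be of this kind. We do not know whether the bound $|M|<8\pi$ holds for all connected embedded minimal surfaces near the doubled equator of $S^3$.

\end{document}
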